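# The Hawking mass of large surfaces and its global maximizers in asymptotically flat manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hawking mass in an arbitrary asymptotically flat three-manifold with non-negative scalar curvature and horizon boundary. We prove that the ADM mass bounds the Hawking mass of every large surface that avoids a fixed neighbourhood of the horizon, without the outward minimizing hypothesis of Huisken and Ilmanen. For every large area, the Hawking mass attains its maximum among these surfaces, and the maximizers are embedded spheres of Willmore type. Their Hawking mass tends to the ADM mass, and they exhaust the manifold unless it contains a Euclidean half-space. We assume no closeness to Schwarzschild, no parity condition and no bound on the genus.

## 1. Introduction

The total mass of an asymptotically flat three-manifold $(M,g)$ with non-negative scalar curvature is measured at infinity by the ADM mass $m$. The mass inside a closed surface $\Sigma$ is often measured by the Hawking mass
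$$m_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\pi}}\Big(1-\frac1{16\pi}\int_\Sigma H^2d\mu\Big).$$
Huisken and Ilmanen [HI] proved that $m_H(\Sigma)\le m$ if $\Sigma$ is connected and outward minimizing. Some hypothesis is needed: joining many spheres near the Schwarzschild horizon by small necks produces surfaces of arbitrarily large Hawking mass (see [K]).

Since $m_H$ is negative for most surfaces, one looks for distinguished ones. The approach through constant mean curvature and isoperimetry, which goes back to Huisken and Yau [HY], is now available without closeness to Schwarzschild (see [CESY]). A more direct approach is to maximize $m_H$ at fixed area. The critical points are the *surfaces of Willmore type*, which solve
$$\Delta H+H(\operatorname{Rc}(\nu,\nu)+|\mathring A|^2+\lambda)=0$$
for some $\lambda\in\mathbb R$. Lamm, Metzger and Schulze [LMS] foliated the ends of small perturbations of Schwarzschild by such spheres. Koerber [K] used the area preserving Willmore flow to show that the leaves maximize $m_H$ among sufficiently centred spheres, and asked in what sense they are global maximizers. The existence and uniqueness of the foliation were extended by Eichmair and Koerber [EK] and by Eichmair, Koerber, Metzger and Schulze [EKMS]. The latter paper records global maximality as an open conjecture, even in Schwarzschild. All of these works rely on an expansion of the metric about Schwarzschild. Existence results for the constrained problem under other hypotheses are due to Wei [We].

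We treat the global problem under the standard decay assumptions. Throughout, $(M,g)$ is complete and connected, with one end in which
$$|\partial^j(g-g_e)|\le C|x|^{-\tau-j},\qquad j\le 2,\quad \tfrac12<\tau<1.$$
The scalar curvature $\operatorname{Sc}$ is non-negative and integrable, and $m>0$. The boundary $\partial M$ is compact, minimal and possibly empty, and $M$ contains no other closed immersed minimal surfaces. The last condition can always be arranged by passing to the exterior region of the end [HI, Lemma 4.1].

A *surface* is a closed, connected, smoothly immersed surface of any topology. We fix an open neighbourhood $U$ of $\partial M$, and take $U=\emptyset$ if $\partial M=\emptyset$.

**Theorem 1.1.** *There is $R_0$ such that every surface $\Sigma\subset M\setminus U$ with $|\Sigma|\ge4\pi R_0^2$ satisfies*
$$m_H(\Sigma)\le m.$$
*Equality holds if and only if $\Sigma$ is embedded and its exterior is isometric to the exterior of a centred sphere in the Schwarzschild manifold of mass $m$. Moreover, there is a compact set outside of which the inequality holds for surfaces of any area.*

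**Theorem 1.2.** *If $U$ is sufficiently small, then for every sufficiently large $R$ the supremum*
$$\mathfrak m(R)=\sup\{m_H(\Sigma):\Sigma\subset M\setminus U,\ |\Sigma|=4\pi R^2\}$$
*is attained. Every maximizer is an embedded sphere of Willmore type that encloses $\partial M$ and is disjoint from $\overline U$. Moreover, $\mathfrak m(R)\to m$ as $R\to\infty$.*

The maximizers are described by the following stability theorem for the inequality.

**Theorem 1.3.** *Let $\Sigma_k\subset M\setminus U$ be surfaces with $|\Sigma_k|\to\infty$ and $m_H(\Sigma_k)\to m$. For large $k$, $\Sigma_k$ is an embedded sphere enclosing $\partial M$, and*
$$\int_{\Sigma_k}(|\mathring A|^2+|\operatorname{Rm}|)\,d\mu\to0.$$
*After passing to a subsequence, one of the following holds.*

*(a) Every compact set is eventually avoided and enclosed by $\Sigma_k$.*

*(b) $M$ contains an isometrically embedded Euclidean half-space, and $\Sigma_k$ converges to its boundary, as varifolds with multiplicity one and locally in Hausdorff distance.*

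The example above shows that $U$ cannot be omitted in Theorem 1.1. Alternative (b) does occur, as we explain at the end of Section 6. We do not prove that the maximizers are unique or that they form a foliation.

The proof of Theorem 1.1 starts from the minimizing hull of $\Sigma$, a device used in a related context by Chodosh and Eichmair [CE]. Passing to the hull lowers $\int H^2$ but may also lower the area, so [HI] does not bound $m_H(\Sigma)$ directly. Our main observation is that the minimal part of the hull can be used to remove mass. A harmonic conformal factor with Neumann data on this part lowers the ADM mass to first order and changes $\int H^2$ only to second order. The gain exceeds the loss by a factor comparable to the area radius. The elliptic estimates are uniform because hulls satisfy a trace inequality, so no curvature estimates are needed.

For Theorem 1.3 we use hulls of small negative mean curvature, together with the Ricci deformation from the rigidity argument of Schoen and Yau [SY]. This shows that the exterior of $\Sigma_k$ becomes flat. Theorem 1.2 then follows by the direct method.

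Section 2 collects preliminaries. Section 3 introduces the hulls and the conformal deformation, and Section 4 proves a quantitative form of the mass inequality. In Section 5 we prove Theorem 1.3. Section 6 completes the proofs and gives an application to the area preserving Willmore flow. The appendix explains the form of the Huisken–Ilmanen inequality that we use.

## 2. Preliminaries

By [HI, Lemma 4.1], $\partial M$ is outward minimizing and $M$ is diffeomorphic to $\mathbb R^3\setminus W$, where $W$ is a finite union of open balls with disjoint closures. We choose the diffeomorphism to agree with the chart at infinity outside a compact set, and extend $g$ smoothly to $\mathbb R^3$.

We write $\varrho=\sqrt{1+|x|^2}$ and $B_r=\{|x|<r\}$, while $B_r(p)$ is a geodesic ball. Diameters are Euclidean. The ambient connection is $\nabla$, and $\operatorname{div}_P$ is the divergence along a two-plane $P$. For a surface $\Sigma$ we define $R$ by $|\Sigma|=4\pi R^2$, and let $\Omega$ be the complement of the unbounded component of $\mathbb R^3\setminus\Sigma$. The surface *encloses* the subsets of $\Omega$. Positive constants $c,C$ depend only on $(M,g)$ and $U$ unless stated otherwise.

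**Theorem 2.1** (Huisken–Ilmanen). *Let $N$ be the connected complement of a bounded open subset of $\mathbb R^3$ with $C^{1,1}$ boundary. Suppose $N$ carries an asymptotically flat metric with non-negative scalar curvature and mass $\tilde m$, and that $\partial N$ is outward minimizing. If $\Gamma$ is a component of $\partial N$ with $m_H(\Gamma)\geq0$ and all other components are minimal, then $m_H(\Gamma)\le\tilde m$. If $\partial N=\Gamma$ is smooth and equality holds, then $N$ is the exterior of a centred sphere in Schwarzschild.*

We have $|\operatorname{Rm}|\le C\varrho^{-2}$, and the injectivity radius is at least $c\varrho$. Hence Simon's monotonicity argument [Si, Section 1], applied to the distance function of $g$, gives
$$\frac{|\Sigma\cap B_r(p)|}{r^2}\le\Big(1+\delta+\frac{Cs^2}{\varrho(p)^2}\Big)\frac{|\Sigma\cap B_s(p)|}{s^2}+\frac C\delta\int_{\Sigma\cap B_s(p)}H^2d\mu\tag{2.1}$$
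for $0<\delta\le1$ and $0<r\le s\le c\varrho(p)$. This also holds for integral varifolds.

We use Allard's compactness theorem for integral varifolds, also with metrics that converge in $C^2$. Where $H^2d\mu$ does not concentrate, (2.1) shows that the supports converge in Hausdorff distance. We also use Willmore's inequality in the following form (see [KS, Appendix A] and [LS, Section 2]). A non-zero compactly supported integral two-varifold in Euclidean space with $H\in L^2$ has $\int H^2\ge16\pi$, with equality only for round spheres of multiplicity one.

**Lemma 2.2.** *For $j\in\{0,1\}$ there is a smooth vector field $X_j$ on $\mathbb R^3$ such that $|X_j|\le C\varrho^{1-j}$, $|\nabla X_j|\le C\varrho^{-j}$, and $\operatorname{div}_PX_j\ge\varrho^{-j}$ for every two-plane $P$ at a point of $M\setminus U$.*

*Proof.* Choose $r_0$ so large that $\overline W\subset B_{r_0}$ and that, for $|x|\ge r_0$, the trace of $\nabla^2|x|$ over any two-plane is at least $1/(2|x|)$. Let $K=\overline{B_{2r_0}}\cap (M\setminus U)$.

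White [Wh, Section 2] shows that the mean curvature flow of the mean convex ball $\overline{B_{3r_0}}$ shrinks to a compact set with two properties: it contains the support of every stationary two-varifold in the ball, and its boundary consists of smooth closed minimal surfaces. This set contains $\overline W$, and by our assumption on $M$ it equals $\overline W$. So no non-zero stationary varifold is supported in $K$.

Consider the functions $P\mapsto\operatorname{div}_PZ$ on the Grassmann bundle of $K$, where $Z$ is a smooth vector field. If none were strictly positive, the Hahn–Banach theorem would give a non-zero positive measure annihilating all of them, that is, a stationary varifold. Hence there is $Z$, supported in $B_{3r_0}$, with $\operatorname{div}_PZ\ge1$ on $K$.

Let $\psi$ be smooth and non-decreasing, with $\psi(t)=0$ for $t\le r_0$ and $\psi(t)=t^{1-j}$ for $t\ge2r_0$. Then $X_j=Z+\Lambda\psi(|x|)\nabla|x|$ has the required properties for large $\Lambda$. ∎

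**Lemma 2.3.** *(i) A closed connected $C^{1,1}$ surface $\Sigma\subset(\mathbb R^3,g)$ with $\int H^2\le16\pi$ has diameter at most $C(1+R)$.*

*(ii) If in addition $\Sigma\subset M\setminus U$ and $R$ is large, then its diameter is at least $cR$. Moreover, there is a vector field $X$ on $\mathbb R^3$ with $|X|\le CR$, $|\nabla X|\le C$ and $\operatorname{div}_\Sigma X\ge1$ on $\Sigma$.*

*Proof.* Let $D=1+\operatorname{diam}\Sigma$.

(i) If $D$ is large, choose $p\in\Sigma$ with $|p|\ge D/3$. There are $n$ disjoint balls of radius $cD/n$ centred on $\Sigma$ within distance $D/6$ of $p$. In one of them $\int H^2\le16\pi/n$. For a large fixed $n$, (2.1) with $r\to0$ gives $|\Sigma|\ge cD^2$.

(ii) Fix a large $r_1$. If $\Sigma$ meets $B_{r_1+4D}$, cut off $X_0$ at scale $CD$. Otherwise pick $p\in\Sigma$ and cut off $x-p$ in $\{|x-p|<2D\}$, where $\nabla(x-p)=\operatorname{Id}+O(r_1^{-\tau})$. In both cases $|X|\le CD$, $|\nabla X|\le C$ and $\operatorname{div}_\Sigma X\ge1$. The first variation formula gives $|\Sigma|\le\int|H||X|\le CDR$. So $D\ge cR$, and $D\le CR$ by (i). ∎

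## 3. Hulls and conformal deformations

We call a surface $\Sigma\subset M\setminus U$ *admissible* if it is in general position, $m_H(\Sigma)\ge m/2$, and $R\ge R_0$ for a large constant $R_0$. Every immersion is a smooth limit of immersions in general position. We shrink $U$ slightly to allow for such approximations.

Let $\Sigma$ be admissible. Let $h=\eta/\varrho$ with $0\le\eta\le\eta_0$, where $\eta_0>0$ is small. Let $E$ minimize
$$|\partial E|+\int_Eh\,dv$$
among bounded sets containing $\Omega\cup W$. A minimizer exists because large coordinate spheres are barriers.

Near a multiple point of $\Sigma$, each local component of $\mathbb R^3\setminus\Omega$ is an intersection of two or three transversal smooth domains. The part of $\mathbb R^3\setminus E$ inside it is an almost minimizer of perimeter, so it has $C^1$ boundary and does not reach the edges. Elsewhere the obstacle is smooth. By the regularity theory of the obstacle problem (see [BK] and [HI, Theorem 1.3]), $\partial E$ is embedded and of class $C^{1,1}$. Almost everywhere on the contact set it has the tangent plane and the mean curvature vector of $\Sigma$ or of $\partial M$. On the remaining *free part*, $H=-h$.

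Let $E'$ be the component of $E$ containing $\Omega$. Since $\partial M$ is outward minimizing, we may assume that the other components are components of $W$. Hardy's inequality $\int_Q\varrho^{-1}\le C|\partial Q|$ shows that $\mathbb R^3\setminus E$ has no bounded component if $\eta_0$ is small. Hence $\Gamma=\partial E'$ is connected.

Let $N$ be the closure of $\mathbb R^3\setminus E$, and let $\nu$ point into $N$. Comparison with $\Omega\cup W$ gives $|\partial N|\le|\Sigma|+|\partial M|$. We let $\alpha$ be the infimum of the areas of surfaces in $N$ enclosing $\Gamma$. If $\eta=0$, then $\alpha=|\Gamma|$.

Subtracting the first variation formulas of $\Sigma$ and $\Gamma$, we find for every vector field $Z$ that
$$\int_{\Sigma\setminus\Gamma}\operatorname{div}_\Sigma Z\,d\mu\le\int_{\Sigma\setminus\Gamma}|H||Z|\,d\mu+\int_{\Gamma\setminus\Sigma}(2|\nabla Z|+h|Z|)\,d\mu.\tag{3.1}$$

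**Lemma 3.1.** *For compactly supported Lipschitz functions $f\ge0$ and $w$,*
$$\int_{\partial N}f\,d\mu\le\int_N(|\nabla f|+hf)\,dv,\tag{3.2}$$
$$\|w\|_{L^4(\partial N)}+\|w\|_{L^6(N)}\le C\|\nabla w\|_{L^2(N)}.\tag{3.3}$$
*In particular, $|\partial N\cap B_r|\le Cr^2$.*

*Proof.* Compare $E$ with $E\cup\{f>t\}$ and integrate in $t$ to obtain (3.2). The Hardy and Sobolev inequalities for the function $f1_N$ on $\mathbb R^3$ give
$$\int_N\varrho^{-1}f+\|f\|_{L^{3/2}(N)}\le C\int_N|\nabla f|+C\int_{\partial N}f.$$
For small $\eta_0$, this and (3.2) imply $\int_{\partial N}f+\|f\|_{L^{3/2}(N)}\le C\int_N|\nabla f|$. Taking $f=w^4$ and using Hölder's inequality proves (3.3). The area bound is (3.2) for a cut-off function. ∎

The next lemma converts a lack of boundary mean curvature into a loss of mass.

**Lemma 3.2.** *There is $c_0>0$ with the following property. Let $\phi\ge0$ be bounded and measurable on $\Gamma$, and put $\sigma=\int_\Gamma\phi\,d\mu$. Suppose that $\sigma\sup\phi\le c_0$ and*
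$$q_\phi:=1-\frac1{16\pi}\int_\Gamma(H+8\phi)_+^2\,d\mu>0.$$
*Then*
$$m-\frac\sigma{2\pi}\ge\sqrt{\frac{(\alpha-CR\sigma)_+}{16\pi}}\;q_\phi.$$

*Proof.* Approximate $\Gamma$ from outside, in $C^1$ and $W^{2,2}$, by smooth surfaces. Approximate $\phi$ in $L^2$ by smooth functions with the same bounds. Inequality (3.3) persists with a uniform constant, and the assertion passes to the limit. So we may assume that $\Gamma$ and $\phi$ are smooth.

Let $v\ge0$ be the harmonic function on $N$ that decays at infinity and satisfies $-\partial_\nu v=\phi$ on $\Gamma$ and $\partial_\nu v=0$ on $\partial N\setminus\Gamma$. Testing with $\min\{v,t\}$ gives
$$\int_N|\nabla\min\{v,t\}|^2dv\le t\sigma.\tag{3.4}$$
By (3.3), $\omega(t):=|\Gamma\cap\{v>t\}|\le C\sigma^2t^{-2}$. Testing with $(v-t)_+$ and using (3.3) again gives
$$(s-t)^4\omega(s)\le C(\sup\phi)^4\omega(t)^3\qquad\text{for }s>t.$$
Stampacchia's iteration lemma [St] and the maximum principle now yield
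$$\sup v\le t+C\,\omega(t)^{1/2}\sup\phi\le t+Ct^{-1}\sigma\sup\phi.$$
Taking $t=1/4$ and $c_0$ small, we obtain $v\le1/2$.

The metric $\tilde g=(1-v)^4g$ on $N$ is asymptotically flat and has non-negative scalar curvature. Its mass is $m-\sigma/2\pi$ by the divergence theorem. The components of $\partial N\setminus\Gamma$ remain minimal, and on $\Gamma$,
$$\tilde H_+^2\,d\tilde\mu=\Big(H+\frac{4\phi}{1-v}\Big)_+^2d\mu\le(H+8\phi)_+^2\,d\mu.$$

Let $\tilde N$ be the exterior of the $\tilde g$-minimizing hull of $E$, and let $\tilde\Gamma$ be the component of $\partial\tilde N$ enclosing $\Gamma$. The other components are minimal, and $\int_{\tilde\Gamma}\tilde H^2d\tilde\mu\le\int_\Gamma\tilde H_+^2d\tilde\mu$.

Since $g/16\le\tilde g\le g$, we have $|\tilde\Gamma|\le CR^2$, and (3.3) holds on $\tilde N$. By (3.4), $|\tilde\Gamma\cap\{v>t\}|\le C\min\{R^2,\sigma^2t^{-2}\}$. Integration in $t$ gives $\int_{\tilde\Gamma}v\,d\mu\le CR\sigma$. Therefore
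$$|\tilde\Gamma|_{\tilde g}\ge|\tilde\Gamma|-4\int_{\tilde\Gamma}v\,d\mu\ge\alpha-CR\sigma.$$
The claim follows from Theorem 2.1 applied to $(\tilde N,\tilde g)$. ∎

From now on we also require $\eta_0\le c_0$.

## 4. The mass inequality

**Proposition 4.1.** *Let $\Sigma$ be admissible and let $\Gamma$ be its hull for $\eta=0$. Put*
$$a=|\Gamma\setminus\Sigma|,\qquad b=|\Sigma\setminus\Gamma|,\qquad e=\int_{\Sigma\setminus\Gamma}H^2d\mu.$$
*Then*
$$m-m_H(\Sigma)\ge c\Big(\frac{a+b}R+Re\Big).$$

*Proof.* Inserting the field $X$ of Lemma 2.3 into (3.1) gives $b\le CR\sqrt{be}+Ca$. Hence
$$b\le C(a+R^2e).\tag{4.1}$$
Let $q=1-\frac1{16\pi}\int_\Gamma H^2d\mu$. Since $H=0$ almost everywhere on $\Gamma\setminus\Sigma$,
$$\frac R2q=m_H(\Sigma)+\frac{Re}{32\pi}\ge\frac m2.\tag{4.2}$$
The diameter of $\Gamma$ is at least that of $\Sigma$, so Lemma 2.3 gives $|\Gamma|\ge cR^2$. Lemma 3.2 with $\phi=0$ then shows that $q\le C/R$.

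Put $\sigma=\min\{a/(16R),2\pi m\}$. Let $\phi$ vanish on $\Gamma\cap\Sigma$ and be constant on $\Gamma\setminus\Sigma$, with integral $\sigma$. Then $\phi\le1/(16R)$, so $\sigma\sup\phi\le c_0$ for large $R$. Moreover,
$$q\ge q_\phi\ge q-\frac\sigma{4\pi R}\ge\frac m{2R}.$$
Thus Lemma 3.2 applies and its right-hand side is positive. This forces $\sigma<2\pi m$, so $\sigma=a/(16R)$.

Using $\alpha=|\Gamma|\ge4\pi R^2-b$ and $\sqrt t\ge\min\{t,1\}$, we obtain
$$m-\frac\sigma{2\pi}\ge\frac R2\Big(1-\frac{b+CR\sigma}{4\pi R^2}\Big)q_\phi\ge\frac R2q-\frac\sigma{8\pi}-C\,\frac{b+R\sigma}{R^2}.$$
By (4.1) and (4.2),
$$m-m_H(\Sigma)\ge\frac{3\sigma}{8\pi}+\frac{Re}{32\pi}-\frac CR(\sigma+Re).$$
The last term is absorbed if $R_0$ is large. A second use of (4.1) completes the proof. ∎

By approximation, $m_H(\Sigma)\le m$ for every sufficiently large surface in $M\setminus U$.

We also note that $b\le CR$. Every surface in $M$ enclosing $\Sigma$ has area at least $|\Gamma|-|\partial M|$, where $\Gamma$ is the hull for $\eta=0$. Consequently,
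$$\alpha\ge|\Sigma|-CR\qquad\text{for every }\eta\in[0,\eta_0].\tag{4.3}$$

## 5. Surfaces of almost maximal mass

In this section, $\Sigma_k$ is a sequence of admissible surfaces with $R_k\to\infty$ and $m_H(\Sigma_k)\to m$. We pass to subsequences freely, and constants may depend on the sequence.

**Lemma 5.1.** *Fix $\eta\in[0,\eta_0]$. If an open ball $B$ lies in $N_k$ for infinitely many $k$, then $g$ is flat in $B$.*

*Proof.* Suppose not. Choose non-negative $\psi,\zeta\in C_c^\infty(B)$ with $\int\psi|\operatorname{Rc}|^2>0$ and $\zeta=1$ on $\operatorname{spt}\psi$. For small $t>0$ put
$$g_t=g-t\psi\operatorname{Rc},\qquad\chi=\operatorname{Sc}(g_t)-\operatorname{Sc}(g),\qquad\phi=\tfrac18(\chi-t^{3/2}\zeta).$$
Then $\chi=O(t)$. The linearization of the scalar curvature gives
$$\sigma:=\int\phi\,dv_{g_t}=\frac t8\int\psi|\operatorname{Rc}|^2dv+O(t^{3/2})>0.$$

Smooth $\Gamma_k$ as in Lemma 3.2. Let $v$ be the decaying solution of $-\Delta_{g_t}v=\phi$ on $N_k$ with $\partial_\nu v=0$. By (3.3), interior estimates and the maximum principle, $|v|\le Ct$ uniformly in $k$. The metric $\tilde g=(1-v)^4g_t$ has mass $m-\sigma/2\pi$, and
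$$(1-v)^5\operatorname{Sc}(\tilde g)=(1-v)\operatorname{Sc}(g)-\chi v+t^{3/2}\zeta\ge0$$
for a small $t$ independent of $k$. We fix this $t$.

The quantity $\int_{\Gamma_k}H_+^2$ is unchanged by the deformation, and it is at most $\int_{\Sigma_k}H^2$. Define $\tilde\Gamma_k$ as in Lemma 3.2. Testing with truncations of $v$ gives $\int_{\tilde\Gamma_k}|v|\le CR_k$ as before. Also $|\tilde\Gamma_k\cap B|\le C$, because $\tilde\Gamma_k$ bounds a minimizing hull. By (4.3), $|\tilde\Gamma_k|_{\tilde g}\ge|\Sigma_k|-CR_k$. Theorem 2.1 now gives
$$m-\frac\sigma{2\pi}\ge(1-C/R_k)\,m_H(\Sigma_k).$$
This is a contradiction for large $k$. ∎

Next we show that $\Sigma_k$ almost coincides with its hull when $\eta>0$.

**Lemma 5.2.** *We have $\Sigma_k\subset B_{CR_k}$. For each fixed $\eta\in(0,\eta_0]$,*
$$\int_{\Sigma_k\triangle\Gamma_k}\varrho^{-1}d\mu+\int_{E_k'\setminus\Omega_k}\varrho^{-2}dv\to0.$$
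*In particular, $|\Sigma_k\cap B_r|\le Cr^2$ for $r\ge1$.*

*Proof.* If the first claim failed, the sets $E'_k$ for $\eta=0$, which have diameter $O(R_k)$, would leave every compact set. By Lemma 5.1, $M$ would be flat, contradicting $m>0$.

Now let $\eta>0$, let $F_k$ be the free part of $\Gamma_k$, and put $e_k=\int_{\Sigma_k\setminus\Gamma_k}H^2$. Choose $\phi=\theta h1_{F_k}/8$, with $\theta\in(0,1]$ such that $\sigma_k=\min\{1,\frac18\int_{F_k}h\}$. Then $(H+8\phi)_+=0$ almost everywhere on $\Gamma_k\setminus\Sigma_k$. Lemma 3.2 and (4.3) give
$$m-\frac{\sigma_k}{2\pi}\ge\Big(1-\frac C{R_k}\Big)\Big(m_H(\Sigma_k)+\frac{R_ke_k}{32\pi}\Big).$$
Hence $\int_{F_k}\varrho^{-1}\to0$ and $R_ke_k\to0$.

If $\Gamma_k$ met $\partial M$, it would cross a fixed collar in $U$. There it is free and has bounded mean curvature, so (2.1) would give $F_k$ a definite area in a compact set. Thus $F_k=\Gamma_k\setminus\Sigma_k$ for large $k$.

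Put $I_k=\int_{\Sigma_k\setminus\Gamma_k}\varrho^{-1}$. Inserting $X_1$ into (3.1) and using $\varrho\le CR_k$ on $\Sigma_k$, we get
$$I_k\le C\sqrt{I_kR_ke_k}+C\int_{F_k}\varrho^{-1}d\mu.$$
So $I_k\to0$.

Finally, the Euclidean divergence of $x/\varrho^2$ is at least $\varrho^{-2}$. Up to a null set, the reduced boundary of $E_k'\setminus\Omega_k$ lies in $\Sigma_k\triangle\Gamma_k$. The volume term therefore tends to zero by the divergence theorem. The area bound follows from Lemma 3.1. ∎

**Lemma 5.3.** *A subsequence of $R_k^{-1}\Sigma_k$ converges to a round sphere of multiplicity one, and $\int_{\Sigma_k\cap B_{r_k}(p_k)}H^2\to0$ whenever $r_k=o(R_k)$. Moreover, for $r\ge1$,*
$$|\Sigma_k\cap B_r|\le\pi r^2\big(1+Cr^{-\tau}+C\|H\|_{L^2(\Sigma_k\cap B_r)}\big).\tag{5.1}$$

*Proof.* Away from the origin, $R_k^{-1}\Sigma_k$ subconverges to an integral varifold in Euclidean space with $\int H^2\le16\pi$. By the quadratic area bound, no area is lost at the origin, and a cut-off argument shows that the origin carries no first variation. The limit has bounded support, so it is a round sphere. Since this sphere accounts for all of the energy $16\pi$, lower semicontinuity excludes concentration of $H^2d\mu$.

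For (5.1), insert $Z=x/\max\{|x|,r\}^2$ into the first variation formula. Up to an error $C\varrho^{-\tau}\max\{|x|,r\}^{-2}$, the divergence $\operatorname{div}_{\Sigma_k}Z$ equals $2/r^2$ inside $B_r$ and $2g(Z,\nu)^2$ outside. The error integrates to $O(r^{-\tau})$. Outside $B_r$ we use $Hg(Z,\nu)\le H^2/8+2g(Z,\nu)^2$ and $\int H^2\le16\pi$. Inside we use Hölder's inequality. ∎

**Lemma 5.4.** *A subsequence satisfies (a) or (b) of Theorem 1.3. Along it, $W\subset\Omega_k$ for large $k$ and $\int_{\Sigma_k}|\operatorname{Rm}|\to0$.*

*Proof.* A subsequence converges to a stationary integral varifold $V$ with support $S\subset M\setminus U$, and $\Sigma_k\to S$ locally in Hausdorff distance. We may assume that each component of $\mathbb R^3\setminus S$ has its compact subsets either eventually inside $\Omega_k$ or eventually outside $\Omega_k$. Let $O$ be the union of the components of the second kind.

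*Step 1: $O$ is flat.* Fix $\eta>0$ and a ball $B\Subset O\setminus\overline W$. Near $B$, the surface $\Gamma_k$ is free and its area tends to zero, so it eventually misses $B$ by (2.1). The volume estimate in Lemma 5.2 then shows that $B\subset N_k$. By Lemma 5.1, $g$ is flat on $O\cap M$.

By the Gauss–Bonnet theorem, $g$ cannot be flat along a minimal sphere. So $O$ contains no component of $\partial M$, and $W\subset\Omega_k$ for large $k$. If $V=0$, then $O=\emptyset$ because $M$ is not flat, and (a) holds. Assume from now on that $V\ne0$.

By (3.2) and Lemma 5.2, letting first $k\to\infty$ and then $\eta\to0$,
$$\int_{\Sigma_k}f_k\,d\mu\le\int_{\mathbb R^3\setminus\Omega_k}|\nabla f_k|\,dv+o(1)\tag{5.2}$$
for uniformly Lipschitz functions $f_k\ge0$ supported in a fixed ball. In the limit, $\int f\,d\|V\|\le\int_O|\nabla f|$, so $S\subset\overline O$. Hence $\operatorname{Rm}\to0$ locally uniformly on the closure of $\mathbb R^3\setminus\Omega_k$.

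*Step 2: $O$ contains a ray that leaves $S$.* Fix $p\in S$ and $T>1$, and let $d=\operatorname{dist}(\cdot,\Omega_k)$. For a simple point $y\in\partial\Omega_k$, let $\gamma_y$ be the outward normal geodesic. Let $t(y)$ be the largest $t\le T$ with $d(\gamma_y(t))=t$. Put $t(y)=0$ on the rest of $\Sigma_k$. By the Heintze–Karcher comparison, the Jacobian of the normal exponential map satisfies
$$J\le1+o(1)+C_T(|H|+H^2)\qquad\text{for }t<t(y),$$
locally uniformly in $y$. Recall that $H\to0$ in $L^2$ on compact sets.

For $s\gg T$, let $\varphi$ be the logarithmic cut-off that equals $1$ on $B_s$ and $0$ outside $B_{s^2}$. Put $f=(\varphi-d/T)_+$. Outside $\Omega_k$, where $f>0$,
$$|\nabla f|\le\frac1T-g(\nabla\varphi,\nabla d)+T|\nabla\varphi|^2.$$
The first two terms equal $-\frac d{dt}f(\gamma_y(t))\ge0$. Integrating along the normal geodesics and using the quadratic area bound, we find
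$$\int_{\mathbb R^3\setminus\Omega_k}|\nabla f|\,dv\le\int_{\Sigma_k}\big(\varphi(y)-f(\gamma_y(t(y)))\big)d\mu+\frac{CT^2}{\log s}+o(1).$$
Since $f=\varphi$ on $\Sigma_k$, (5.2) gives
$$\int_{\Sigma_k}f(\gamma_y(t(y)))\,d\mu\le\frac{CT^2}{\log s}+o(1).$$
If $t(y)\le T/2$ on all of $\Sigma_k\cap B_1(p)$, the left side is at least $\frac12|\Sigma_k\cap B_1(p)|\ge c$. This is impossible for large $s$ and $k$. Letting $k\to\infty$ and then $T\to\infty$, we obtain a unit speed geodesic $\gamma$ with $\gamma(0)\in S$ and $B_t(\gamma(t))\subset O$ for all $t>0$.

*Step 3: the half-space.* Let $\mathbb H=\{y_3>0\}\subset\mathbb R^3$. The exponential maps of the flat balls $B_t(\gamma(t))$ fit together to a local isometry $\Phi:\mathbb H\to O$ with $\Phi(te_3)=\gamma(t)$. Being an exponential map, $\Phi$ extends smoothly to $\overline{\mathbb H}$. The immersed plane $P=\Phi(\partial\mathbb H)$ is totally geodesic and meets $S$ at $\gamma(0)$.

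We use the strong maximum principle of Solomon and White [SW]: if the support of a stationary varifold touches a smooth minimal surface from one side, it contains that surface locally. It gives $P\subset S$. Consequently, $\operatorname{dist}(\Phi(y),S)=y_3$.

Suppose that $\Phi(y)=\Phi(y')$ with $y\ne y'$ in $\overline{\mathbb H}$. Then $y_3=y'_3$. The two sheets of the horizontal plane of this height are tangent, since otherwise points of different heights would have the same image. As the sheets are totally geodesic, there is an isometry $\iota$ of this plane with $\iota(y)=y'$ and $\Phi\circ\iota=\Phi$. It has no fixed point because $\Phi$ is locally injective. So $\iota^2$ is a non-trivial translation, and $\Phi\circ\iota^2=\Phi$ on $\mathbb H$. This produces closed geodesics of fixed length through every $\gamma(t)$, which is impossible in an asymptotically flat end.

Hence $\Phi$ is injective. The plane $P$ is properly embedded because $V$ has locally finite mass. Since $P$ is flat, $|P\cap B_r|\ge(1-o(1))\pi r^2$. By (5.1), the stationary integral varifold $V-|P|$ has mass $o(r^2)$ in $B_r$. It therefore has compact support by (2.1), and it vanishes by Lemma 2.2. This proves (b).

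In both cases $\operatorname{Rm}=0$ on $S$. The quadratic area bound gives $\int_{\Sigma_k\setminus B_r}|\operatorname{Rm}|\le Cr^{-\tau}$. Hence $\int_{\Sigma_k}|\operatorname{Rm}|\to0$. ∎

**Lemma 5.5.** *Let $p_k\in\Sigma_k$ and $0<r_k\le CR_k$. A subsequence of $r_k^{-1}(\Sigma_k-p_k)$ converges, as varifolds and locally in Hausdorff distance, to a smooth properly embedded plane or sphere of multiplicity one.*

*Proof.* Suppose first that $r_k\ge c\varrho(p_k)$. If $r_k$ is bounded, apply Lemma 5.4. If $r_k$ is comparable to $R_k$, apply Lemma 5.3. Otherwise $1\ll r_k\ll R_k$, and the limit is a stationary integral varifold in Euclidean space. By (5.1) its density at infinity is at most one, so it is a plane. Hausdorff convergence also holds at the point corresponding to the origin, since $\Sigma_k$ is connected.

Now suppose that $r_k=o(\varrho(p_k))$. By the first case, applied at scale $\varrho(p_k)$, there are $s_k$ with $r_k\ll s_k\ll\varrho(p_k)$ and $|\Sigma_k\cap B_{s_k}(p_k)|=(\pi+o(1))s_k^2$. By (2.1) and Lemma 5.3, the limit at scale $r_k$ is stationary with density at most one at infinity. It is again a plane. ∎

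*Proof of Theorem 1.3.* Assume first that the surfaces are in general position. By Lemma 5.5, their density ratios at radii tending to zero converge to one. So $\Sigma_k$ is embedded for large $k$.

There is an integer $n$ such that, for large $k$, any $p,p'\in\Sigma_k$ are joined by a chain of at most $n$ steps in $\Sigma_k$, each of length at most $|p-p'|/2$. Otherwise, rescaling by $|p-p'|$ would contradict the connectedness of the limits in Lemma 5.5. Iterating, we see that $p$ and $p'$ are joined by a path in $\Sigma_k$ of diameter at most $2n|p-p'|$.

Suppose that $\Sigma_k$ is not simply connected for infinitely many $k$. Let $r_k>0$ be the infimum of the diameters of its non-contractible loops. Choose such a loop of diameter at most $2r_k$, and rescale by $r_k$ about one of its points. The limit is simply connected, so a nearby loop in the limit bounds a disc. Triangulate this disc finely, move the vertices to nearby points of $\Sigma_k$, and join adjacent vertices by the paths above. For large $k$, this writes the chosen loop as a product of conjugates of loops of diameter less than $r_k$, a contradiction.

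Thus $\Sigma_k$ is a sphere. The integrated Gauss equation gives
$$2\int_{\Sigma_k}|\mathring A|^2d\mu\le\int_{\Sigma_k}H^2d\mu-16\pi+C\int_{\Sigma_k}|\operatorname{Rm}|\,d\mu,$$
and the remaining assertions follow from Lemma 5.4.

In general, a multiple point of $\Sigma_k$ would give a density ratio greater than $3/2$ at some radius below $1/k$. A sufficiently close approximation in general position would inherit this, contradicting Lemma 5.5. So $\Sigma_k$ is embedded for large $k$, and the first case applies. ∎

## 6. The existence of maximizers

*Proof of Theorem 1.1.* The inequality was proved in Section 4. If equality holds and $R_0$ is large, Theorem 1.3 shows that $\Sigma$ is embedded and encloses $\partial M$. Proposition 4.1 gives $\Sigma=\Gamma=\partial N$, and Theorem 2.1 gives the rigidity. The converse is clear.

For the last assertion, suppose that surfaces with $m_H>m$ leave every compact set. Their areas are bounded above by the first assertion and below by $16\pi m^2$. Hence $\int H^2\le16\pi-c$, and their diameters are bounded by Lemma 2.3. After translation, they subconverge to a varifold in Euclidean space that violates Willmore's inequality. ∎

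We need two results of Mondino and Rivière for immersions of $S^2$ into a closed manifold.

1. Consider conformal immersions with bounded area, bounded $\int|A|^2$ and diameter bounded below. A subsequence decomposes into finitely many *bubbles*. These are weak, possibly branched, conformal immersions of class $W^{2,2}\cap W^{1,\infty}$, obtained as weak limits of reparametrizations away from finitely many points. Their areas add up to the limit of the areas, and the total of $\int H^2$ is lower semicontinuous (see [MR1, MR2]).
2. An unbranched weak conformal immersion that is critical for $\int H^2$ under an area constraint is smooth (see [MR2]).

*Proof of Theorem 1.2.* The Hawking mass of large coordinate spheres tends to $m$ (see [FST]). Together with Theorem 1.1, this gives $\mathfrak m(R)\to m$.

There is $d_0>0$ such that no flat totally geodesic plane in $M$ comes within distance $2d_0$ of $\partial M$. Otherwise a limit of such planes would touch $\partial M$. By the maximum principle it would cover one of the boundary spheres, which is impossible. Let $U$ lie in the $d_0$-neighbourhood of $\partial M$.

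By Theorem 1.3 and a contradiction argument, there is $\delta>0$ with the following property. For large $R$, every competitor with $m_H\ge m-\delta$ is an embedded sphere that encloses $\partial M$, has distance at least $3d_0/2$ from it, and satisfies $\int|\operatorname{Rm}|\le1$. By Lemma 5.2 it also lies in $B_{CR}$.

Fix a large $R$ with $\mathfrak m(R)>m-\delta$ and take a maximizing sequence. It stays in a compact set, which we regard as part of a closed manifold. By the Gauss equation $\int|A|^2$ is bounded, and by Lemma 2.3 the diameter is bounded below. Let $\xi^1,\dots,\xi^n$ be the bubbles, and let $\beta_i$ be the total branching order of $\xi^i$. The Gauss–Bonnet formula for branched immersions (see [MR1, Section 2]) and lower semicontinuity give
$$\sum_{i=1}^n(4\pi+2\pi\beta_i)\le\sum_{i=1}^n\int_{\xi^i}\Big(\frac14H^2+|\operatorname{Rm}|\Big)d\mu\le4\pi+1.$$
So there is a single bubble $\xi$, and it is unbranched. It has area $4\pi R^2$, is disjoint from $\overline U$, and satisfies $m_H(\xi)\ge\mathfrak m(R)$.

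Let $\xi'$ be any $W^{2,2}\cap W^{1,\infty}$ immersion into $M\setminus\overline U$ with uniformly non-degenerate differential and area $4\pi R^2$. By the Poincaré inequality, the differentials of its mollifications are uniformly close to the essential range of $d\xi'$. The mollifications are therefore smooth immersions, and their area and $\int H^2$ converge. Their area can be corrected by the flow of $X_0$, which increases area at a positive rate. Hence $m_H(\xi')\le\mathfrak m(R)$.

It follows that $\xi$ is an area-constrained minimizer of $\int H^2$ among such maps, and the constraint is non-degenerate. By the second result above, $\xi$ is smooth, so the supremum is attained. Every maximizer has the properties listed above. Since it avoids $\overline U$, it is of Willmore type. ∎

Theorem 1.3 also confines the area preserving Willmore flow, without the centring assumption made in [K].

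**Corollary 6.1.** *Suppose in addition that $(M,g)$ is asymptotically Schwarzschild in the sense of [K]. There is $\delta>0$ such that the area preserving Willmore flow starting at any sufficiently large surface in $M\setminus U$ with $m_H\ge m-\delta$ exists for all times and subconverges to a sphere of Willmore type.*

*Proof.* The Ricci tensor does not vanish near infinity, so (b) is impossible. Let $K$ be a large compact set with $\overline U$ in its interior. For small $\delta$, every large surface in $M\setminus U$ with $m_H\ge m-\delta$ is a sphere that avoids and encloses $K$. The flow preserves area and does not decrease $m_H$, so by continuity it never meets $K$.

Jachan's theorem ([J]; see [K, Theorem 2.2]) gives long time existence and subconvergence for flows of surfaces homologous to a coordinate sphere that satisfy $\int H^2<32\pi$ and avoid a sufficiently large compact set. It applies here. ∎

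**Remark.** Carlotto and Schoen [CS] constructed scalar-flat asymptotically flat metrics on $\mathbb R^3$ with $m>0$ that are Euclidean outside a cone $\{x_3\ge c|x|\}$. By the maximum principle, the half-space $\{x_3<0\}$ lies in the exterior region.

Let $S_R$ be the coordinate sphere of radius $R$ centred at $z=(R-1)e_3$. It passes through $-e_3$, while $S_R$ and its exterior meet the cone only where $|x|\ge cR$. With $G$ the Einstein tensor, the Gauss equation gives
$$m_H(S_R)=-\frac1{8\pi}\int_{S_R}G(x-z,\nu)\,d\mu+O(R^{1-2\tau}).$$
By the divergence theorem in the exterior of $S_R$ and the formula for $m$ in terms of $G$ (see [MT]), the right side tends to $m$. So alternative (b) cannot be removed from Theorem 1.3.

## Appendix A. On Theorem 2.1

The inequality is recorded for exterior regions in [JL]. For convenience, we indicate how the proof in [HI] gives the form stated above.

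Extend the metric to $\mathbb R^3$, and let $W'$ be the union of the regions bounded by the minimal components. Start the weak inverse mean curvature flow at $\Gamma$. Its level sets are connected because $\mathbb R^3$ is simply connected. By [HI, Sections 4 and 5], the Hawking mass does not decrease as long as the flow avoids $W'$.

When the flow is about to enter $W'$, take the strictly minimizing hull of the union of $W'$ and the enclosed region, as in [HI, Section 6]. Restart the flow from the component containing that region, and let $W'$ consist of the remaining components, which have minimal boundary. Such a jump does not decrease the area and does not increase $\int H^2$. It therefore does not decrease a non-negative Hawking mass.

After finitely many jumps $W'$ is empty. The comparison with the ADM mass is then [HI, Section 7], extended to all $\tau>1/2$ in [BFM]. In the case of equality the Hawking mass is constant along the flow, and the argument of [HI, Section 8] applies.
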